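\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cited}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Mut}{Mut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Volume-preserving maps and mutations]{Volume-preserving birational maps that are not products of mutations}
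\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that mutations do not generate the group of volume-preserving birational maps of the complex three-dimensional torus. In every dimension $n\ge3$, this group has a free quotient of uncountable rank in which all mutations become trivial.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The groups $\Bir(T,\Omega)$ and $\Mut(T)$}
Let $T=(\C^*)^n$, and let $\Bir(T,\Omega)$ be the group of birational maps of $T$ that preserve the volume form
$$\Omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}.$$
A \emph{mutation} is a conjugate, under $\GL_n(\Z)$, of a map
\begin{equation}\label{Eq:Mut}
(x_1,\dots,x_n)\mapsto (x_1,\dots,x_{n-1},P(x_1,\dots,x_{n-1})\,x_n),
\end{equation}
where $P$ is any non-zero rational function. This includes the mutations of cluster varieties and those of Laurent polynomials \cite{ACGK}.

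The mutations generate a subgroup $\Mut(T)\subset\Bir(T,\Omega)$, which contains the translations and $\SL_n(\Z)$. Adding $\GL_n(\Z)$ gives a group $\Mut^\pm(T)$. Its elements preserve $\Omega$ up to sign, and those that preserve $\Omega$ form the subgroup $\Mut(T)$, of index $2$.

For $n=2$ one has $\Mut(T)=\Bir(T,\Omega)$, by a theorem of Blanc \cite{Blanc}. Hacking and Keating proved that any two toric models of a log Calabi--Yau surface are related by elementary transformations \cite[Proposition~3.27]{HK}, and this is the basis of Lutz's proof of the classification of $T$-polygons \cite{Lutz}. Whether volume-preserving maps factor into mutations in higher dimension is a question usually attributed to Corti. Its role in mirror symmetry is explained in the introduction of \cite{Lutz}. In this paper we answer it in the negative for $n=3$, and give a new obstruction for all $n\ge3$.

\subsection{The maps $\varphi_{r,h}$}
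From now on $n\ge3$, and the coordinates of $T$ are written $(x,y,t)$, with $t=(t_1,\dots,t_{n-2})$. For a polynomial $r=r(t)$, put
\begin{equation}\label{Eq:a}
a=\frac{x^2+ry^2-1}{xy},\qquad \delta=a^2-4r.
\end{equation}
The fibres of $(a,t)$ are open subsets of the conics $x^2-axy+ry^2=1$. Every polynomial $h=h(a,t)$ defines a rotation of these conics, namely the map $\varphi_{r,h}\in\Bir(T,\Omega)$ that fixes $t$ and sends $(x,y)$ to
\begin{equation}\label{Eq:phi}
\left(\frac{(1+\delta h^2)x+2h(2ry-ax)}{1-\delta h^2},\ \frac{(1+\delta h^2)y+2h(ay-2x)}{1-\delta h^2}\right).
\end{equation}
A mutation also rotates a family of punctured conics. The difference is that its two punctures $x_n=0,\infty$ are rational over the base, whereas here they are exchanged by monodromy.

\subsection{The results}
\begin{theorem}\label{Thm:Free}
Let $n\ge3$. There is a surjective homomorphism from $\Bir(T,\Omega)$ onto a free group of rank $2^{\aleph_0}$ whose kernel contains all mutations.

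If $r$ is general of degree $2n$ and $h$ is general of sufficiently large degree, then $\varphi_{r,h}$ does not belong to the normal subgroup generated by the mutations.
\end{theorem}

A free group has no non-trivial element that is of finite order or infinitely divisible. The kernel therefore also contains all elements of finite order and all algebraic subgroups. Even with these and any countable set of further elements, the mutations do not generate $\Bir(T,\Omega)$.

The failure already occurs inside a single affine variety. By an \emph{affine log Calabi--Yau variety} we mean a smooth affine variety $U$ with a nowhere vanishing volume form $\Omega_U$ that has at most simple poles at infinity. A \emph{torus chart} is an open immersion $j\colon T\to U$ with $j^*\Omega_U=\Omega$. The \emph{period} of a Laurent polynomial is the sequence of constant terms of its powers.

\begin{theorem}\label{Thm:Charts}
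Let $n\ge3$ and $s\ge2$. There are an affine log Calabi--Yau variety $U$ of dimension $n$, torus charts $j_1,\dots,j_s$ and a regular function $f$ on $U$ with the following properties.
\begin{enumerate}
\item For $k\ne l$, the transition map $j_l^{-1}j_k$ is not in $\Mut^\pm(T)$.
\item The Laurent polynomials $j_k^*f$ have the same period, and no element of $\Mut^\pm(T)$ sends one of them to another.
\end{enumerate}
\end{theorem}

The method has a parallel in the work of Blanc and Dolgachev on cluster algebras of rank $2$ \cite{BD}. They decompose an isomorphism of affine surfaces into \emph{fibered modifications}. Each of these preserves a $\C^*$-fibration and transfers self-intersection, one unit at a time, from one boundary section to the other. We count such transfers in higher dimension, over divisors of the base of the fibration. The count has a sign, because $\Omega$ has opposite residues on the two branches of the boundary, and we keep a separate count for each class of fibrations. The fibrations we count are families of the conic bundle $a$ on the surface $X(2,2)$ of \cite{BD}, which is isomorphic to $x^2-axy+y^2=1$.

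To prove that the count does not depend on the decomposition, we use the presentation of the Sarkisov groupoid by Blanc, Lamy and Zimmermann \cite{BLZ}, and their use of covering gonality. They obtain homomorphisms from $\Bir(\p^n)$ to free products of sums of copies of $\Z/2\Z$. These record a conic bundle only up to birational equivalence. Our conic bundles are birationally trivial, as are those of mutations, and it is the form $\Omega$ that separates them. Integer-valued counts of links appear in \cite{BSY}, for fibrations in Severi--Brauer surfaces and $n\ge4$.

The closest earlier result is due to Loginov and Zhang \cite{LZ}. Building on the motivic invariants of Lin and Shinder \cite{LS}, they show that $\Bir(T,\Omega)$ is not generated by pseudo-regularizable maps when $n\ge4$, or when $n\ge3$ and the ground field is a number field. A mutation is an automorphism of an open subset of $T$, so this answers the question in those cases. The invariants of \cite{LS} vanish on $\Bir(\p^3_\C)$, and as far as we know the case of complex threefolds was open. The maps $\varphi_{r,h}$ are themselves automorphisms of open subsets, so the method of \cite{LZ} does not detect them in any dimension.

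Theorem~\ref{Thm:Free} is proved in Section~\ref{Sec:Count}, by means of Propositions~\ref{Prop:Cocycle} and~\ref{Prop:Values}. The two parts of Theorem~\ref{Thm:Charts} follow from Propositions~\ref{Prop:Charts} and~\ref{Prop:Laurent}.

\section{Conic bundles with a non-split boundary}\label{Sec:Conic}
All varieties are defined over $\C$, and $F=\C(x,y,t)$ is the function field of $T$. A birational map $\psi$ of $T$ acts on valuations by $(\psi w)(f)=w(\psi^*f)$, and on subfields by $\psi K=(\psi^*)^{-1}K$.

A general hypersurface of degree $2n$ in $\p^{n-2}$ is smooth and is preserved by no non-trivial projective transformation. For $n=3$ this concerns six points on a line; for $n\ge4$ see \cite{Poonen}. These hypersurfaces have moduli. We can therefore fix a set $\calR$ of $2^{\aleph_0}$ polynomials $r\in\C[t]$ of degree $2n$ whose hypersurfaces have both properties and are pairwise projectively inequivalent. Any given general polynomial can be included in $\calR$.

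For $r\in\calR$, with $a,\delta$ as in \eqref{Eq:a}, we set
$$K_r=\C(a,t)\subset F,\qquad L_r=K_r(\lambda),\quad\text{where }\lambda^2-a\lambda+r=0.$$
Then $L_r=\C(\lambda,t)$. The involution of $L_r$ over $K_r$ is denoted by a bar, so that $\bar\lambda=r/\lambda$. We extend it to the field $FL_r=F\otimes_{K_r}L_r$, and put
$$\theta=\lambda-\bar\lambda,\qquad \xi=x-\lambda y,\qquad \omega=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_{n-2}}{t_{n-2}},\qquad \eta=\frac{d\lambda}{\lambda}\wedge\omega .$$
Note that $\theta^2=\delta$, $\xi\bar\xi=1$ and $FL_r=L_r(\xi)$.

\begin{lemma}\label{Lem:Form}
The field $F$ is purely transcendental over $K_r$, and
$$\Omega=\pm\frac{d\xi}{\xi}\wedge\eta .$$
There is exactly one discrete valuation $p$ of $F$, trivial on $K_r$, along which $\Omega$ has a pole. Its residue field is $L_r$, the residue of $\Omega$ is $\pm\eta$, and $\xi$ has a simple zero at the tautological $L_r$-point of $p$ and a simple pole at the conjugate point.
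\end{lemma}
\begin{proof}
Put $Q=x^2-axy+ry^2$. The field $F$ is the function field of the conic $Q=1$ over $K_r$, which has the rational point $(1,0)$.

Consider the form $dx\wedge dy\wedge da\wedge\omega/(Q-1)$ in the independent variables $x,y,a,t$. Since $\partial Q/\partial a=-xy$, its Poincar\'e residue along $Q=1$ is $\pm\Omega$. We have $Q=\xi\bar\xi$ and
$$d\xi\wedge d\bar\xi\wedge da\wedge\omega=\theta\,dx\wedge dy\wedge da\wedge\omega,\qquad da\wedge\omega=\theta\,\eta .$$
So the same form equals $d\xi\wedge d\bar\xi\wedge\eta/(\xi\bar\xi-1)$, whose residue is $\pm\,d\xi/\xi\wedge\eta$.

The poles of $\Omega$ on the conic are thus $\xi=0$ and $\xi=\infty$. These are the conjugate points at infinity $x/y=\lambda$ and $x/y=\bar\lambda$, which form one closed point $p$.
\end{proof}

\begin{definition}\label{Def:Rot}
For $u\in L_r^*$, the $L_r$-automorphism $\xi\mapsto (u/\bar u)\,\xi$ of $FL_r$ commutes with the bar. It descends to a birational map $\tau_u$ of $T$, which fixes $a$ and $t$. By Lemma~\ref{Lem:Form}, $\tau_u\in\Bir(T,\Omega)$.
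\end{definition}

We have $\theta\xi=(2ry-ax)-\lambda(ay-2x)$. It follows that the map \eqref{Eq:phi} is $\varphi_{r,h}=\tau_{1+\theta h}$.

\begin{proposition}\label{Prop:Rigid}
Let $r,r'\in\calR$ and $\psi\in\Bir(T,\Omega)$ be such that $\psi^*K_{r'}=K_r$. Then $r=r'$, the map $\psi$ preserves $p$, and it acts on the residue field $L_r$ either trivially or by
$$\varepsilon\colon(\lambda,t)\mapsto(-\lambda,t).$$
\end{proposition}
\begin{proof}
By Lemma~\ref{Lem:Form}, $\psi$ induces an isomorphism $L_{r'}\to L_r$ that commutes with the involutions and respects the residues of $\Omega$.

Let $Z=\p(\calO\oplus\calO(n))\to\p^{n-2}$ be the model of $L_r$ with fibre coordinate $\lambda$, and let $R_r\subset Z$ be the divisor $\lambda^2=r$. It is a smooth double cover of $\p^{n-2}$, branched along $r=0$. Since $K_Z+R_r$ is the pull-back of $\calO(1)$, the canonical class of $R_r$ is ample.

A divisorial valuation of $K_r$ whose residue field is not uniruled is a prime divisor of $\p^{n-1}$, because exceptional divisors over a smooth variety are ruled. Among such divisors only $\delta=0$ ramifies in $L_r$. Hence $R_r$ is the only ramified divisorial valuation of $L_r$ that is not uniruled, and $\psi$ sends $R_r$ to $R_{r'}$.

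We now use the classical method of adjoint forms. Consider the rational $(n-1)$-forms of $L_r$ that have at most a simple pole along $R_r$ and no pole along any other divisor of any smooth model. As $Z$ and $R_r$ are smooth, they form the space
$$H^0(Z,K_Z+R_r)=\Big\{\ell(t)\,\frac{d\lambda\wedge dt_1\wedge\dots\wedge dt_{n-2}}{\lambda^2-r}\ \Big|\ \deg\ell\le1\Big\}.$$
The map $\psi$ identifies these spaces for $r$ and $r'$. Taking ratios, we see that it acts on $t$ by a projective transformation. This transformation sends the branch locus of $R_r\to\p^{n-2}$ to that of $R_{r'}\to\p^{n-2}$. By the choice of $\calR$, we get $r=r'$ and $\psi^*t=t$.

Since $\psi^*\eta=\eta$, we have $\psi^*\lambda=b\lambda$ with $b\in\C(t)^*$. This commutes with $\lambda\mapsto r/\lambda$ only if $b^2=1$.
\end{proof}

The \emph{covering gonality} of a variety is the least gonality of a curve through a general point. It is a birational invariant, equal to $1$ exactly for uniruled varieties. We use the following estimate \cite[Lemma~1.3 and Theorem~1.10]{BDELU}. Let $\Gamma$ be smooth and projective, and let $H$ be the pull-back of a hyperplane under a morphism from $\Gamma$ to a projective space that is birational onto its image. If $K_\Gamma-kH$ is effective for some $k\ge0$, then the covering gonality of $\Gamma$ is at least $k+2$.

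Let $B_r^\circ$ be the variety $\theta^2=\delta$, $\theta\neq0$, in the affine space with coordinates $(\theta,a,t)$. It is an \'etale double cover of the open subset $\delta\ne0$ of $\A^{n-1}$, with function field $L_r$.

\begin{lemma}\label{Lem:Gonality}
Fix $r\in\calR$ and $d\ge1$. If $h(a,t)$ is general of sufficiently large degree $m$, then $1+\theta h=0$ defines a smooth irreducible divisor of $B_r^\circ$ whose covering gonality is greater than $d$.
\end{lemma}
\begin{proof}
Choose a smooth projective compactification $Z_0$ of $B_r^\circ$ on which $(a,t)$ defines a morphism to $\p^{n-1}$. The pull-back $H$ of a hyperplane is big, so $K_{Z_0}+m_0H$ is effective for some $m_0$.

Consider the linear system spanned by $1$ and the functions $\theta h$ with $\deg h\le m$. It has no base point on $B_r^\circ$. By blowing up outside $B_r^\circ$, we obtain a smooth model $Z\to Z_0$ on which its moving part $M$ is free. The subsystem spanned by the $\theta h$ has moving part $mH$, so $M-mH$ is effective. Hence $K_Z+M-(m-m_0)H$ is effective.

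By Bertini's theorems, a general member $\Gamma$ of our system is smooth and irreducible. By adjunction, $K_\Gamma-(m-m_0)H|_\Gamma$ is effective. The morphism $\Gamma\to\p^{n-1}$ is birational onto its image, since $\theta=-1/h$ on $\Gamma$. The estimate above gives the result.
\end{proof}

\section{Birational maps between Mori fibre spaces}\label{Sec:Mori}
\begin{definition}
A \emph{model} is a Mori fibre space $X\to B$, with $X$ projective, $\mathbb{Q}$-factorial and terminal, together with an isomorphism $\C(X)\simeq F$. Isomorphic models are identified. A model is a \emph{conic model} if $\dim B=n-1$, and its \emph{base field} is then $\C(B)\subset F$.
\end{definition}

The group $\Bir(T)$ acts on the set of models. Any two models are related by the birational map that induces the identity on $F$, and we say that they are joined by a \emph{link} if this map is a Sarkisov link.

Recall that a link of type I extracts a divisor and contracts none, that a link of type III does the opposite, and that a link of type IV is an isomorphism in codimension one. A link of type II extracts one divisor and contracts another, and its two ends have the same base $B$. If they are conic models, these two divisors dominate a prime divisor of $B$, called the \emph{marking} of the link.

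We will use the following results of Blanc, Lamy and Zimmermann. They build on \cite{HM13} and \cite{Kaloghiros}, and the third one relies on Birkar's boundedness theorem \cite{Birkar}.

\begin{cited}[{\cite[Theorem 4.28 and Proposition 5.3]{BLZ}}]\label{Thm:BLZ}\
\begin{enumerate}
\item Any two models are joined by a chain of links.
\item Every closed chain of links is a consequence of the trivial relations (a link followed by its inverse) and of the \emph{elementary relations}. An elementary relation is a closed chain attached to a rank $3$ fibration $W\to S$. For each model $X\to B$ in it, the induced map $X\dashrightarrow S$ factors through a surjective morphism $B\to S$ with connected fibres.
\item There is an integer $d_n\ge1$ with the following property. If a link of type {\rm II} between conic models occurs in an elementary relation with $\dim S\le n-2$, then its marking has covering gonality at most $d_n$.
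\end{enumerate}
\end{cited}

In \cite{BLZ} the first two assertions are stated for the groupoid of birational maps between Mori fibre spaces. A relation in this groupoid becomes a closed chain of models once the function field of one of its terms is identified with $F$. The bound in the third assertion also involves the connecting gonality of $W$, which is $1$ here because $W$ is rational.

\begin{example}\label{Exa:Fibered}
Let $X=\p(\calO\oplus\calO(k))\to B=\p^{n-1}$, with disjoint sections $S_0$ and $S_\infty$, and let $\Gamma\subset B$ be a prime divisor. Let $Y\to X$ be the blow-up of the copy of $\Gamma$ in $S_0$. Contracting the strict transform of the preimage of $\Gamma$ gives a second bundle $X'$ of the same form. If $z$ is a local fibre coordinate vanishing on $S_0$ and $P$ is a local equation of $\Gamma$, then $z/P$ is a fibre coordinate on $X'$.

Let us check that $X\dashrightarrow X'$ is a link of type II, even if $\Gamma$ is singular. The variety $Y$ is a conic bundle over $B$, and its singular points lie in the charts $zw=P$, over $\operatorname{Sing}\Gamma$. It is factorial, because the exceptional divisor is irreducible and Cartier and has smooth complement. The strict transform $\tilde S_0$ avoids $\operatorname{Sing}Y$, and $K_Y+\tilde S_0$ is the pull-back of $K_X+S_0$. A divisor over $Y$ with centre in $\operatorname{Sing}Y$ has a centre of codimension at least $3$ on $X$. Its discrepancy for the smooth pair $(X,S_0)$ is then at least $1$. So $Y$ is terminal, and $Y\to X$, $Y\to X'$ are its two extremal contractions over $B$.

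Over a curve that meets $\Gamma$ transversally at a general point, this link is the elementary step of the fibered modifications in \cite[Example~3.4]{BD}.
\end{example}

\begin{lemma}\label{Lem:Chain}
Let $K=\C(u_1,\dots,u_{n-1})$ and $F=K(z)$, and let $X$ be the model $\p^{n-1}\times\p^1\to\p^{n-1}$ given by these coordinates. If $\psi\in\Bir(T)$ acts trivially on $K$, then $X$ and $\psi X$ are joined by a chain of links in which all models are conic with base field $K$.
\end{lemma}
\begin{proof}
The model $\psi X$ is obtained by replacing $z$ with its image under an element of $\PGL_2(K)$. This group is generated by $\PGL_2(\C)$, which does not change the model, and by the maps $z\mapsto z/P$, where $P$ is an irreducible polynomial. Such a map is the composition of the link of Example~\ref{Exa:Fibered} with marking $P=0$ and of $\deg P$ links marked by the hyperplane at infinity.
\end{proof}

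\section{Counting fibered modifications}\label{Sec:Count}
Fix an integer $N\ge1$; the value $N=1$ is enough for Theorem~\ref{Thm:Free}. For each $r\in\calR$, choose a general polynomial $h=h_r(a,t)$ of large degree $m$, and put
$$g_i=1+i\theta h,\qquad \Gamma_i=\{g_i=0\}\subset B_r^\circ\qquad(i=1,\dots,N).$$
By Lemma~\ref{Lem:Gonality}, we may assume that each $\Gamma_i$ is smooth and irreducible, with covering gonality greater than $d_n$. The $2N$ divisors $\Gamma_i,\bar\Gamma_i$ are pairwise disjoint, since $\theta h$ takes different constant values on them. Viewing divisors as valuations of $L_r$, we set
$$\calP_r=\{\Gamma_1,\dots,\Gamma_N,\varepsilon\Gamma_1,\dots,\varepsilon\Gamma_N\}.$$
This set is stable under $\varepsilon$. Each $v\in\calP_r$ differs from its conjugate. So $v|_{K_r}$ splits in $L_r$ and has the same residue field as $v$.

No $\bar\Gamma_i$ belongs to $\calP_r$. Indeed, if $\bar\Gamma_i=\varepsilon\Gamma_j$, then $i\,h(a,t)-j\,h(-a,t)$ vanishes on the image of $\Gamma_i$ in $\A^{n-1}$. This image is the irreducible hypersurface $1-i^2\delta h^2=0$, of degree greater than $m$. Hence $h(-a,t)$ would be proportional to $h(a,t)$, which is false for general $h$. It follows that
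\begin{equation}\label{Eq:One}
\sum_{v\in\calP_r}v(g_i/\bar g_i)=1\qquad(i=1,\dots,N).
\end{equation}

\begin{lemma}\label{Lem:Divisor}
Let $X\to B$ be a conic model with base field $K_r$, and let $v\in\calP_r$. Then $v|_{K_r}$ is the valuation of a prime divisor $\Gamma\subset B$. Exactly one prime divisor $E_v(X)\subset X$ dominates $\Gamma$, and its valuation restricts to $v$ on $K_r$.
\end{lemma}
\begin{proof}
The base $B$ has klt singularities \cite[Corollary~4.6]{Fujino}, so the fibres of any resolution of $B$ are rationally chain connected \cite[Corollary~1.5]{HM07}. Every exceptional divisor over $B$ is therefore uniruled. The residue field of $v$ is not uniruled, which proves the first assertion.

Let $E\subset X$ be a prime divisor that dominates $\Gamma$. It does not meet the general fibre, so it is numerically trivial over $B$, the relative Picard rank being $1$. If a second divisor dominated $\Gamma$, the connected fibre over a general point of $\Gamma$ would contain a curve with positive intersection with $E$. Hence $E$ is unique.

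Over the generic point of $\Gamma$, the terminal variety $X$ is regular. The generic fibre has a rational point (Lemma~\ref{Lem:Form}), which extends to a section there. So $E$ has multiplicity one in its fibre.
\end{proof}

Since $v|_{K_r}$ splits in $L_r$, the valuation of $E_v(X)$ has a unique extension $w_{v,X}$ to $FL_r$ that restricts to $v$ on $L_r$. This extension takes values in $\Z$.

\begin{definition}
For conic models $X,X'$ with base field $K_r$, we set
$$\nu_r(X,X')=\sum_{v\in\calP_r}\big(w_{v,X'}(\xi)-w_{v,X}(\xi)\big)\in\Z .$$
\end{definition}

Clearly $\nu_r(X,X'')=\nu_r(X,X')+\nu_r(X',X'')$. A step as in Example~\ref{Exa:Fibered}, centred on one of the two branches $\xi=0,\infty$ of the boundary, changes $w_{v,X}(\xi)$ by $1$ or $-1$ according to the branch. Thus $\nu_r$ is the signed count described in the introduction.

\begin{lemma}\label{Lem:Invariant}
If $\psi\in\Bir(T,\Omega)$ preserves $K_r$, then $\nu_r(\psi X,\psi X')=\nu_r(X,X')$.
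\end{lemma}
\begin{proof}
By Proposition~\ref{Prop:Rigid}, $\psi$ preserves $p$ and acts on $L_r$ by $1$ or $\varepsilon$. In particular it permutes $\calP_r$. Its actions on $F$ and $L_r$ define an automorphism of $FL_r$ that fixes the tautological point of $p$, and hence also the conjugate point. So $\psi^*\xi=b\,\xi$ for some $b\in L_r^*$, and
$$w_{\psi v,\psi X}(\xi)=w_{v,X}(\psi^*\xi)=w_{v,X}(\xi)+v(b).$$
The terms $v(b)$ are the same for $X$ and $X'$, and cancel.
\end{proof}

We say that a subfield $K\subset F$ has \emph{type} $r\in\calR$ if $\psi K=K_r$ for some $\psi\in\Bir(T,\Omega)$. By Proposition~\ref{Prop:Rigid}, a subfield has at most one type. For conic models $X,X'$ with the same base field $K$ of type $r$, we define $\nu_r(X,X')=\nu_r(\psi X,\psi X')$. By Lemma~\ref{Lem:Invariant}, this does not depend on $\psi$.

Let $\Phi$ be the free group on symbols $e_r$, $r\in\calR$. We give a link from $X$ to $X'$ the \emph{label} $e_r^{\nu_r(X,X')}$ if $X$ and $X'$ are conic models with the same base field and this field has type $r$. All other links get the label $1$. Labels are invariant under $\Bir(T,\Omega)$.

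\begin{proposition}\label{Prop:Cocycle}
The product of the labels along a chain of links from $X$ to $X'$ depends only on $X$ and $X'$.
\end{proposition}
\begin{proof}
Inverse links have inverse labels. By Theorem~\ref{Thm:BLZ}, it is enough to show that the product is $1$ for an elementary relation, attached to $W\to S$.

Suppose first that $\dim S=n-1$. All models in the relation are then conic, with base field $\C(S)$. If this field has no type, all labels are $1$. If it has type $r$, the product is $1$ by the additivity of $\nu_r$.

Suppose now that $\dim S\le n-2$. We claim that all labels are $1$. Otherwise, after applying an element of $\Bir(T,\Omega)$, the relation contains a link between conic models $X,X'$ with base field $K_r$ such that $\nu_r(X,X')\ne0$. For some $v\in\calP_r$, the divisors $E_v(X)$ and $E_v(X')$ then define different valuations. By the uniqueness in Lemma~\ref{Lem:Divisor}, the link contracts $E_v(X)$ and extracts $E_v(X')$. It is therefore of type II, and its marking is the divisor $v|_{K_r}$. This divisor has covering gonality greater than $d_n$, which contradicts Theorem~\ref{Thm:BLZ}(3).
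\end{proof}

Denote this product by $c(X,X')$. It satisfies $c(X,X'')=c(X,X')c(X',X'')$, and $c(\psi X,\psi X')=c(X,X')$ for $\psi\in\Bir(T,\Omega)$. Fixing a model $X_0$, we obtain a homomorphism
$$\rho\colon\Bir(T,\Omega)\to\Phi,\qquad\rho(\psi)=c(X_0,\psi X_0).$$
For any other model $X$ we have
\begin{equation}\label{Eq:Conj}
\rho(\psi)=c(X_0,X)\,c(X,\psi X)\,c(X_0,X)^{-1}.
\end{equation}

\begin{proposition}\label{Prop:Values}
The kernel of $\rho$ contains $\Mut(T)$. For $r\in\calR$ and $u\in L_r^*$, the element $\rho(\tau_u)$ is conjugate to $e_r^k$, where $k=\sum_{v\in\calP_r}v(u/\bar u)$.
\end{proposition}
\begin{proof}
Let $\psi$ be a mutation. In suitable monomial coordinates it has the form \eqref{Eq:Mut}, so it acts trivially on $K=\C(x_1,\dots,x_{n-1})$. The form $\Omega$ has poles along two valuations that are trivial on $K$, namely $x_n=0$ and $x_n=\infty$. By Lemma~\ref{Lem:Form}, $K$ has no type. All labels in the chain given by Lemma~\ref{Lem:Chain} are therefore $1$, and $\rho(\psi)=1$ by \eqref{Eq:Conj}.

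The map $\tau_u$ acts trivially on $K_r$, and $F$ is purely transcendental over $K_r$. Lemma~\ref{Lem:Chain} gives a model $X$ and a chain from $X$ to $\tau_uX$ in which all base fields are $K_r$. By additivity, $c(X,\tau_uX)=e_r^{\nu_r(X,\tau_uX)}$. Finally
$$w_{v,\tau_uX}(\xi)=w_{v,X}(\tau_u^*\xi)=w_{v,X}(\xi)+v(u/\bar u),$$
so that $\nu_r(X,\tau_uX)=k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Free}]
By Proposition~\ref{Prop:Values} and \eqref{Eq:One}, the image of $\varphi_{r,h_r}=\tau_{g_1}$ is conjugate to $e_r$, while all mutations are in the kernel of $\rho$. This gives the second assertion.

The image of $\rho$ is a subgroup of $\Phi$, hence free. It surjects onto the abelianization of $\Phi$, so its rank is at least $2^{\aleph_0}$. The rank cannot be larger, since this is the cardinality of $\Bir(T,\Omega)$.
\end{proof}

\begin{remark}
For $n=3$, we can view $\varphi_{r,h}$ as a birational map of the two-dimensional torus over $\C(t)$ that preserves $dx\wedge dy/xy$. Mutations of that torus are mutations of $T$. So the generation theorem of \cite{Blanc} does not extend to the ground field $\C(t)$.
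\end{remark}

\section{Torus charts of an affine variety}\label{Sec:Charts}
We fix $r\in\calR$ and keep $N$, $h$ and $g_i$ as in Section~\ref{Sec:Count}. Put
$$D=\prod_{i=1}^N g_i\bar g_i=\prod_{i=1}^N(1-i^2\delta h^2)\in\C[a,t],\qquad Q=x^2-axy+ry^2 .$$
In $\A^3\times(\C^*)^{n-2}$, with coordinates $(x,y,a,t)$, consider the hypersurfaces
$$V=\{Q=1\},\qquad U=\{Q=D\}.$$
By \eqref{Eq:a}, the torus $T$ is the open subset $xy\ne0$ of $V$. For $k=0,\dots,N$, the element
$$G_k=g_1\cdots g_k\,\bar g_{k+1}\cdots\bar g_N\in\C[a,t][\lambda]$$
has norm $D$. Multiplying $x-\lambda y$ by $G_k$ therefore defines a morphism $j_k\colon V\to U$, which fixes $a$ and $t$.

\begin{proposition}\label{Prop:Charts}
The variety $U$ is an affine log Calabi--Yau variety, and $j_0,\dots,j_N$ restrict to torus charts. For $k>l$, the image of $j_l^{-1}j_k$ under $\rho$ is conjugate to $e_r^{k-l}$. In particular, $j_l^{-1}j_k\notin\Mut^\pm(T)$.
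\end{proposition}
\begin{proof}
The hypersurface $D=0$ is disjoint from $\delta=0$. It is smooth, because its preimage in $B_r^\circ$ is the disjoint union of the $\Gamma_i$ and the $\bar\Gamma_i$.

At a singular point of $U$, the derivatives of $Q$ in $x$ and $y$ vanish. By Euler's identity $Q=0$, so $D=0$ and $\delta\neq0$. This forces $x=y=0$, and then $dD=0$, a contradiction. Hence $U$ is smooth, and the Poincar\'e residue $\Omega_U$ of $dx\wedge dy\wedge da\wedge\omega/(Q-D)$ vanishes nowhere.

The map $j_k$ is an isomorphism over the open subset $D\neq0$ of the base. Over $\delta\ne0$, we make the \'etale base change to $B_r^\circ$. The map becomes
$$\{\xi\bar\xi=1\}\to\{\xi\bar\xi=G_k\bar G_k\},\qquad(\xi,\bar\xi)\mapsto(G_k\xi,\bar G_k\bar\xi).$$
The functions $G_k$ and $\bar G_k$ have no common zero. Where $G_k$ is invertible, this map is an isomorphism onto the open subset $\xi\ne0$, and similarly for $\bar G_k$. So $j_k$ is an open immersion.

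As in Lemma~\ref{Lem:Form}, $\Omega_U=\pm\,d\xi/\xi\wedge\eta$. After a choice of sign, $j_k^*\Omega_U=\Omega$ for all $k$. Since $\Omega$ has at most a simple pole along any divisor over $T$, the form $\Omega_U$ has at most simple poles at infinity.

For $k>l$, the transition map $j_l^{-1}j_k$ multiplies $\xi$ by $G_k/G_l$, so it equals $\tau_u$ with $u=g_{l+1}\cdots g_k$. Its image under $\rho$ is given by Proposition~\ref{Prop:Values} and \eqref{Eq:One}. It is thus not in $\Mut(T)$. As it preserves $\Omega$, it is not in $\Mut^\pm(T)$ either.
\end{proof}

\section{Laurent polynomials with the same period}\label{Sec:Laurent}
It remains to compare the restrictions of a regular function on $U$ to the charts $j_k$.

\begin{lemma}\label{Lem:Period}
For every regular function $f$ on $U$, the constant term of the Laurent polynomial $j_k^*f$ does not depend on $k$.
\end{lemma}
\begin{proof}
The function $\delta h^2$ is a non-constant Laurent polynomial on $T$. So there is a translate $\Sigma\subset T$ of the compact torus $(S^1)^n$ on which one of its non-constant monomials dominates and $|\delta h^2|>1$. The constant term of $j_k^*f$ is the integral of $j_k^*(f\Omega_U)$ over $\Sigma$, divided by $(2\pi\sqrt{-1})^n$.

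Let $k\ge1$. For $\sigma\in[0,1]$, multiplication of $x-\lambda y$ by
$$G_{k-1}\,\frac{(\sigma+k\theta h)^2}{\sigma^2-k^2\delta h^2}$$
defines a map $\Sigma\to U$, because the fraction has norm $1$ and its denominator does not vanish on $\Sigma$. For $\sigma=1$ this map is $j_k$. For $\sigma=0$ it is $j_{k-1}$ composed with $(x,y)\mapsto(-x,-y)$, which preserves $\Sigma$ and its orientation. The form $f\Omega_U$ is closed, so the integrals for $k$ and $k-1$ agree.
\end{proof}

\begin{proposition}\label{Prop:Laurent}
Let $f$ be a general polynomial of sufficiently large degree in some closed embedding of $U$ in an affine space. Then the Laurent polynomials $f_k=j_k^*f$, $k=0,\dots,N$, have the same period, and each orbit of $\Mut^\pm(T)$ contains at most two of the indices $k$.
\end{proposition}
\begin{proof}
The first assertion is Lemma~\ref{Lem:Period}, applied to the powers of $f$.

Let $Y$ be a resolution of the projective closure of $U$, and let $H$ be the pull-back of a hyperplane. For large $m$, the divisor $K_Y+mH$ is big. If $f$ is general of degree $m$, Bertini's theorems and adjunction show that the general fibre of $f$ is irreducible and of general type. The generic fibre then has a finite group of birational automorphisms. In other words, the stabilizer of each $f_l$ in $\Bir(T)$ is finite.

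Suppose that $f_k=\psi^*f_l$ with $\psi\in\Mut(T)$, and put $\tau=j_l^{-1}j_k$. We also have $f_k=\tau^*f_l$, so $\tau\psi^{-1}$ fixes $f_l$ and has finite order. Since $\Phi$ is torsion-free, $\rho(\tau)=\rho(\tau\psi^{-1})=1$. By Proposition~\ref{Prop:Charts}, $k=l$.

Thus the $f_k$ lie in distinct orbits of $\Mut(T)$, and this group has index $2$ in $\Mut^\pm(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Charts}]
Take $N=2s-1$. By Proposition~\ref{Prop:Laurent}, the $2s$ polynomials $f_k$ meet at least $s$ orbits of $\Mut^\pm(T)$. Keep one chart for each of $s$ such orbits, and apply Proposition~\ref{Prop:Charts}.
\end{proof}

\begin{remark}
The Laurent polynomials of Theorem~\ref{Thm:Charts} have fibres of general type. Our results do not decide whether two mirrors of the same Fano manifold, whose fibres are Calabi--Yau, must be related by mutations. Nor do they decide the analogue of Theorem~\ref{Thm:Free} for maps preserving an invariant symplectic form on a torus of dimension at least $4$.
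\end{remark}

\begin{thebibliography}{99}

\bibitem{ACGK} M. Akhtar, T. Coates, S. Galkin, A. Kasprzyk, \textit{Minkowski polynomials and mutations}. SIGMA {\bf 8} (2012), Paper 094.

\bibitem{BDELU} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, B. Ullery, \textit{Measures of irrationality for hypersurfaces of large degree}. Compos. Math. {\bf 153} (2017), 2368--2393.

\bibitem{Birkar} C. Birkar, \textit{Singularities of linear systems and boundedness of Fano varieties}. Ann. of Math. (2) {\bf 193} (2021), 347--405.

\bibitem{Blanc} J. Blanc, \textit{Symplectic birational transformations of the plane}. Osaka J. Math. {\bf 50} (2013), 573--590.

\bibitem{BD} J. Blanc, I. Dolgachev, \textit{Automorphisms of cluster algebras of rank 2}. Transform. Groups {\bf 20} (2015), 1--20.

\bibitem{BLZ} J. Blanc, S. Lamy, S. Zimmermann, \textit{Quotients of higher-dimensional Cremona groups}. Acta Math. {\bf 226} (2021), 211--318.

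\bibitem{BSY} J. Blanc, J. Schneider, E. Yasinsky, \textit{Birational maps of Severi--Brauer surfaces, with applications to Cremona groups of higher rank}. Preprint, 2022.

\bibitem{Fujino} O. Fujino, \textit{Applications of Kawamata's positivity theorem}. Proc. Japan Acad. Ser. A {\bf 75} (1999), 75--79.

\bibitem{HK} P. Hacking, A. Keating, \textit{Homological mirror symmetry for log Calabi--Yau surfaces}, with an appendix by W. Lutz. arXiv:2005.05010.

\bibitem{HM07} C. Hacon, J. McKernan, \textit{On Shokurov's rational connectedness conjecture}. Duke Math. J. {\bf 138} (2007), 119--136.

\bibitem{HM13} C. Hacon, J. McKernan, \textit{The Sarkisov program}. J. Algebraic Geom. {\bf 22} (2013), 389--405.

\bibitem{Kaloghiros} A.-S. Kaloghiros, \textit{Relations in the Sarkisov program}. Compos. Math. {\bf 149} (2013), 1685--1709.

\bibitem{LS} H.-Y. Lin, E. Shinder, \textit{Motivic invariants of birational maps}. Ann. of Math. (2) {\bf 199} (2024), 445--478.

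\bibitem{LZ} K. Loginov, Z. Zhang, \textit{Birational invariants of volume preserving maps}. Preprint, 2024.

\bibitem{Lutz} W. Lutz, \textit{Mirrors to del Pezzo surfaces and the classification of $T$-polygons}. SIGMA {\bf 20} (2024), Paper 095.

\bibitem{Poonen} B. Poonen, \textit{Varieties without extra automorphisms III: hypersurfaces}. Finite Fields Appl. {\bf 11} (2005), 230--268.

\end{thebibliography}

\end{document}
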